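# Real valued η-invariants, triangulations and Chern-Simons currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a combinatorial formula for the real valued ρ invariant of Atiyah-Patodi-Singer. It holds for every unitary flat bundle over every closed oriented manifold of odd dimension. The invariant is the limit, under subdivision, of a finite sum of arctangents of eigenvalues of the simplicial linking form. The convergence is exponentially fast, and the limit exists for all PL manifolds. We then remove the spin condition from Zhang's mod $\mathbf Z$ formula for η invariants through Chern-Simons currents on a sphere. For Signature operators twisted by unitary flat bundles, we determine the missing integer from a single finite triangulation. This answers two questions of Zhang, one of which goes back to Atiyah, Patodi and Singer.

## §1. Introduction

Let $D$ be a Dirac type operator on a closed Riemannian manifold $Y$ of odd dimension $n=2m-1$. Atiyah, Patodi and Singer [APS1] measure the asymmetry of its spectrum by the value $\eta(D)$ at $s=0$ of the meromorphic continuation of $\sum_{\lambda\ne0}{\rm sgn}(\lambda)|\lambda|^{-s}$. The reduced invariant is
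$$\bar\eta(D)=\tfrac12\left(\eta(D)+\dim\ker D\right).$$

Suppose that $Y$ is oriented, and let $F$ be a unitary flat bundle of rank $r$. The Signature operator $B_F$ acts on $F$-valued forms of even degree $2p$ by $i^m(-1)^{p+1}(*d-d*)$. By [APS2, Theorem 2.4], the real number
$$\rho(Y,F)=\eta(B_F)-r\,\eta(B_{\mathbf C})\tag{1.1}$$
is independent of the metric.

For spin $Y$, Zhang [Z, Theorem 2.3] expressed $\bar\eta(D)$ mod $\mathbf Z$ as the integral of a Chern-Simons current over a sphere containing $Y$. The current involves a bundle isomorphism $W$ supplied by Bott periodicity, and a change of $W$ changes the integral by an integer. Some $W$ therefore gives an equality in $\mathbf R$. But in the resulting formula for the Signature operator [Z, Theorem 4.2], this $W$ is selected by the η invariant itself. Zhang asked whether the spin condition can be dropped [Z, Remark 4.3], and whether the correct isomorphisms can be identified topologically [Z, Remark 4.4]. He noted that the latter would settle the question, implicit in [APS2, p. 406], of describing the real number (1.1) topologically.

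The mod $\mathbf Z$ theory was developed further in [FXZ] and [FrL]. Liu [L] identified the integer in the underlying embedding formula of Bismut-Zhang [BZ] as a spectral flow, which is again an analytic quantity. Topological descriptions of (1.1) are known when a multiple of $(Y,F)$ bounds with $F$ extending flatly [APS2], and mod $\mathbf Z$ in general [APS3]. They are also known for its jumps along paths of representations [FaL] and for its $L^2$ analogue [CW].

In this article we answer both questions. To a triangulation $K$ we attach a finite Hermitian matrix $A_{K,F}$, built from the coboundary and the cup product. If $K_k$ is the $k$-th edgewise subdivision, we prove that
$$\rho(Y,F)=\frac2\pi\Big({\rm Tr}\arctan A_{K_k,F}-r\,{\rm Tr}\arctan A_{K_k,\mathbf C}\Big)+O(re^{-ck}),\tag{1.2}$$
uniformly in $F$. No metric enters the right hand side, and nothing is assumed about $\pi_1(Y)$ or $H^*(Y,F)$. Once the error is less than $1$, formula (1.2) identifies $W$. For general Dirac operators we remove the spin condition but keep the congruence, since no metric independent choice of $W$ is possible there (Remark 5.4).

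Formula (1.2) is an analogue for η invariants of the approach of Dodziuk-Patodi [DP] and Müller [Mü] to analytic torsion. From it we take the use of Whitney forms and the cancellation of local terms between two flat bundles. The operators $d+d^*\pm S$ and the deformation to a hyperbolic form in Section 3 come from Higson-Roe [HR]. Refined triangulations and rescaled metrics were used with these operators to compare $K$-theory classes in [WXY] and [LXY]. For related lattice index formulas, see [AF]. What we add is a numerical invariant of a single complex whose variation is local up to an exponentially small error.

Section 2 states the combinatorial formula. Section 3 proves a comparison theorem, from which the formula is derived in Section 4. Section 5 treats the Chern-Simons currents.

## §2. A combinatorial formula for ρ invariants

We define the η invariant of a triangulation in a) and state the formula in b). In c) we show that the passage to the limit is needed. Manifolds are taken to be connected, and inner products are linear in the first variable.

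**a). The η invariant of a triangulation**

Let $Y$ be a closed oriented PL manifold of dimension $n=2m-1$ with a PL triangulation $K$. A cochain $a\in C^p(K,F)$ assigns to each oriented $p$-simplex $\sigma$ a parallel section $a(\sigma)$ of $F$ over $\sigma$, which changes sign with the orientation. Let $\delta$ be the coboundary. Set $\langle a,b\rangle=\sum_\sigma\langle a(\sigma),b(\sigma)\rangle$, each simplex being counted once.

For $a\in C^p(K,F)$ and $b\in C^{n-p}(K,F)$, the alternating cup product pairing is
$$\beta(a,b)=\frac1{(n+1)!}\sum_{(v_0,\dots,v_n)}\pm\,\langle a(v_0\dots v_p),\,b(v_p\dots v_n)\rangle.\tag{2.1}$$
The sum runs over all orderings of the vertices of all $n$-simplices, and the sign compares the ordering with the orientation of $Y$. One has
$$\beta(a,b)=\overline{\beta(b,a)},\qquad \beta(\delta a,b)+(-1)^{\deg a}\beta(a,\delta b)=0.\tag{2.2}$$

Put $\kappa_m=1$ for $m$ even and $\kappa_m=-i$ for $m$ odd. By (2.2), the linking form
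$$\langle A_{K,F}\,\delta a,\delta b\rangle=2\kappa_m\,\beta(\delta a,b),\qquad a,b\in C^{m-1}(K,F),\tag{2.3}$$
defines a self-adjoint endomorphism $A_{K,F}$ of $\delta C^{m-1}(K,F)$.

**Definition 2.1** We set
$$\eta(K,F)=\frac2\pi{\rm Tr}\left[\arctan A_{K,F}\right],\qquad \rho(K,F)=\eta(K,F)-r\,\eta(K,\mathbf C).$$

**b). Convergence under subdivision**

Order the vertices of $K$. This identifies each $p$-simplex with $\{k\ge x_1\ge\dots\ge x_p\ge0\}$. Cutting along the hyperplanes $x_i\in\mathbf Z$ and $x_i-x_j\in\mathbf Z$ gives the edgewise subdivision $K_k$ (cf. [EG]). Each $n$-simplex of $K$ is cut into $k^n$ simplices. After magnification by $k$, these are translates of finitely many simplices which do not depend on $k$.

**Theorem 2.2** *(i) The sequence $\rho(K_k,F)$ converges to a number $\rho_{\rm PL}(Y,F)$ which depends only on $F$ and the oriented PL manifold $Y$. There are $C,c>0$, depending only on $K$, such that for every unitary flat bundle $F$ of any rank $r$ and every $k\geq1$,*
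$$|\rho(K_k,F)-\rho_{\rm PL}(Y,F)|\le C\,r\,e^{-ck}.\tag{2.4}$$

*(ii) If $Y$ is smooth and $K$ is a smooth triangulation, then $\rho_{\rm PL}(Y,F)=\rho(Y,F)$ in $\mathbf R$.*

The proof of (i) uses no differential operators.

**Remark 2.3** Let $K$ be a triangulation of $\mathbf R/\mathbf Z$ with $N$ edges. Let the sections of $F$ be the functions with $a(x+1)=e^{i\theta}a(x)$, where $0<\theta<2\pi$. The eigenvalues of $A_{K,F}$ are $\cot\frac{\theta+2\pi j}{2N}$ for $0\le j<N$, and $\eta(K,\mathbf C)=0$. Hence $\rho(K,F)=1-\theta/\pi=\rho(S^1,F)$ for every $K$.

**c). The limit cannot be omitted**

**Proposition 2.4** *In every odd dimension $n\ge3$ there is a pair $(Y,F)$ such that $\rho(K,F)\ne\rho(Y,F)$ for all triangulations $K$.*

*Proof.* Suppose that the holonomy matrices of $F$ have entries in a field $\mathbf K\subset\mathbf C$ which contains $i$ and is stable under conjugation. Then $A=A_{K,F}$ is defined over $\mathbf K$. Since
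$$e^{i\pi\eta(K,F)}=\det(1+iA)/\det(1-iA),$$
we get $e^{i\pi\rho(K,F)}\in\mathbf K$.

For a spherical space form $Y=S^n/G$ with holonomy representation $\alpha$, [APS2, Section 2] gives
$$\rho(Y,F)=\pm\frac1{|G|}\sum_{g\ne1}({\rm tr}\,\alpha(g)-r)\prod_{j=1}^m\Big(-i\cot\frac{\theta_j(g)}2\Big),$$
where the $\theta_j(g)$ are the rotation angles of $g$.

For $m=2$, take the binary tetrahedral group and its defining representation, with $\mathbf K=\mathbf Q(i)$. Then $|\rho|=\frac1{24}\sum_{g\ne1}(2+{\rm tr}\,g)=11/6$.

For $m\ge3$, let $\mathbf Z/3$ act on $\mathbf C^m$ by scalars and let $\alpha$ be a nontrivial character, with $\mathbf K=\mathbf Q(e^{\pi i/6})$. Then $|\rho|=3^{-\lceil m/2\rceil}$.

In both cases the root of unity $e^{i\pi\rho}$ is not in $\mathbf K$. Q.E.D.

## §3. A comparison theorem

In a) we extend Definition 2.1 to complexes of Hilbert spaces. In b) we prove an invertibility estimate and a variation formula. These are combined with finite propagation in c).

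**a). Complexes with duality**

A *complex with duality* consists of:

- a graded Hilbert space $E=\bigoplus_{p=0}^nE^p$;
- a bounded differential $d$ of degree one with closed range;
- a self-adjoint trace class operator $S$ with $SE^p\subset E^{n-p}$ and $Sd+d^*S=0$.

Thus $S$ is a chain map from $(E,d)$ to $(E,-d^*)$, and $Sd$ is skew-adjoint. Let $\varepsilon$ act by $(-1)^p$ on $E^p$.

Write $E=E_{\rm ex}\oplus E_{\rm h}\oplus E_{\rm co}$ orthogonally, with $E_{\rm ex}={\rm Im}\,d$ and $E_{\rm co}={\rm Im}\,d^*$. The operator $S$ maps $E_{\rm ex}$ into $E_{\rm co}$, and $d^*:E_{\rm ex}\to E_{\rm co}$ is invertible. So there is a unique operator $A$ on $E_{\rm ex}$ with
$$d^*A=iS|_{E_{\rm ex}},\qquad\text{that is,}\qquad\langle A\,dx,dy\rangle=i\langle S\,dx,y\rangle.\tag{3.1}$$
It is self-adjoint and of trace class. Since it exchanges the degrees $p$ and $2m-p$, we may define
$$\eta(E)=\frac2\pi{\rm Tr}\left[\arctan A|_{E^m_{\rm ex}}\right]=(-1)^m\frac2\pi{\rm Tr}\left[\varepsilon\arctan A\right].\tag{3.2}$$
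This number is additive under direct sums and changes sign with $S$.

Define constants by $c_m=-2i\kappa_m$ and $c_{p+1}=(-1)^pc_p$. Then $|c_p|=2$ and $c_{n-p}=\overline{c_p}$. By (2.2), the formula
$$\langle S_Ka,b\rangle=c_p\,\beta(a,b),\qquad a\in C^p(K,F),\tag{3.3}$$
makes $C^*(K,F)$ a complex with duality. Its invariant (3.2) is $\eta(K,F)$.

**b). Invertibility and variation**

Set $T_\pm=d+d^*\pm S$. The first lemma is a quantitative form of the invertibility criterion in [HR].

**Lemma 3.1** *Suppose that $dQ+Qd^*=0$ and $QS=1+dH+Hd$, where $Q$, $H$, $S$ have norm at most $\Lambda$. Then $T_\pm$ are invertible, and $\|T_\pm^{-1}\|\le7\Lambda+6\Lambda^3$.*

*Proof.* Replacing $(S,Q)$ by $(-S,-Q)$ if necessary, we consider $y=T_+x$. Since $d^*S$ is skew-adjoint, ${\rm Re}\langle y,dx\rangle=\|dx\|^2$. Hence $\|dx\|\le\|y\|$, and $y'=d^*x+Sx$ satisfies $\|y'\|\le2\|y\|$.

Applying $Q$ to $y'$ gives
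$$x=dz+v,\qquad z=(Q-H)x,\qquad v=Qy'-H\,dx.$$
Here $\|z\|\le2\Lambda\|x\|$ and $\|v\|\le3\Lambda\|y\|$. Now
$$\|x\|^2=\langle d^*x,z\rangle+\langle x,v\rangle=\langle y',z\rangle-\langle S\,dz,z\rangle-\langle Sv,z\rangle+\langle x,v\rangle.$$
The term $\langle S\,dz,z\rangle$ is purely imaginary. Taking real parts gives $\|x\|\le(7\Lambda+6\Lambda^3)\|y\|$. As $T_+$ is self-adjoint, the lemma follows. Q.E.D.

**Lemma 3.2** *Let $E_u=(E,d,S_0+u\dot S)$, $0\le u\le1$, be complexes with duality for which $T_\pm$ are invertible. Then*
$$\frac d{du}\eta(E_u)=\frac{(-1)^mi}{2\pi}\,{\rm Tr}\left[\varepsilon\left(T_+^{-1}+T_-^{-1}\right)\dot S\right].\tag{3.4}$$

*Proof.* The operators $A$ form an affine family of self-adjoint trace class operators. So the left hand side is $(-1)^m2t/\pi$, where $t={\rm Tr}[\varepsilon(1+A^2)^{-1}\dot A]$ is real.

View $T_\pm$ and $\dot S$ as maps
$$E_{\rm ex}\oplus E_{\rm h}\oplus E_{\rm co}\longrightarrow E_{\rm co}\oplus E_{\rm h}\oplus E_{\rm ex}.$$
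They are upper triangular, since they send ${\rm Im}\,d$ into ${\rm Im}\,d^*$ and $\ker d$ into $\ker d^*$.

By (3.1), the diagonal blocks of $T_\pm$ are $X_\pm=d^*(1\mp iA)$, the compression $\pm S_{\rm h}$ of $\pm S$ to $E_{\rm h}$, and $X_\pm^*$. The outer two are invertible, hence so is the middle one. The diagonal blocks of $\dot S$ are $X'=-id^*\dot A$, $\dot S_{\rm h}$ and $X'^*$.

The trace in (3.4) is therefore a sum of three terms. The term from $E_{\rm h}$ vanishes. The term from $E_{\rm ex}$ is
$$\sum_\pm{\rm Tr}[\varepsilon X_\pm^{-1}X']=-2it.$$
Since $X_\pm$ anticommute with $\varepsilon$, the term from $E_{\rm co}$ is minus the conjugate of this, which is again $-2it$. The total is $-4it$. Q.E.D.

The point of (3.4) is that $d^{-1}$, which enters the definition of $A$, does not occur on the right hand side.

**c). Local families**

Fix a length metric on $Y$ and lift it to the universal cover $\widetilde Y$. Let ${\rm dist}_k$ be $k$ times this metric, and let $\Gamma=\pi_1(Y)$. There is $a_0>0$ such that ${\rm dist}_k(y,\gamma y)\ge a_0k$ for all $y$ and all $\gamma\in\Gamma\setminus\{1\}$.

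Our Hilbert spaces will consist of cochains or of $L^2$ forms, a cell being regarded as located at its barycentre. An operator over $\widetilde Y$ has *propagation* at most $R$ if it moves supports by at most $R$ for ${\rm dist}_k$.

Objects on $Y$ with values in $F$ are equivariant $\mathbf C^r$-valued objects on $\widetilde Y$. So a $\Gamma$-equivariant operator $P$ of finite propagation induces an operator $P_F$ on them. This respects sums, products and adjoints. If the propagation is less than $a_0k/2$, and $P_F$, $P_{\mathbf C}$ are of trace class, then
$${\rm Tr}[P_F]=r\,{\rm Tr}[P_{\mathbf C}].\tag{3.5}$$
Indeed, partition $Y$ into finitely many Borel sets having lifts of diameter less than $a_0k/2$. The compression of $P_F$ to each set is equivalent to $r$ copies of the compression of $P_{\mathbf C}$.

We now consider families indexed by all large $k$ and by a set of flat bundles $F$ containing $\mathbf C$. A family of operators is *local* if it is induced as above by operators whose propagation is bounded independently of $k$.

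From now on, all chain maps and homotopies are required to be bounded uniformly in $k$ and $F$, and $\simeq$ denotes homotopy in this sense. Homotopies and homotopy inverses need not be local.

A family $E=(E_{k,F})$ of complexes with duality is *admissible* if:

- $d$ and $S$ are local and uniformly bounded;
- the trace norm of $S$ is $O(rk^n)$;
- $S$ is a homotopy equivalence.

Put $\rho_k(E,F)=\eta(E_{k,F})-r\,\eta(E_{k,\mathbf C})$.

**Theorem 3.3** *Let $E$, $E'$ be admissible. Let $f:E'\to E$ be a local chain map which is a homotopy equivalence and satisfies $f^*Sf\simeq S'$. Then there are $C,c>0$ such that for large $k$,*
$$|\rho_k(E,F)-\rho_k(E',F)|\le C\,r\,e^{-ck}.$$

*Proof.* On $E\oplus E'$ consider the duality operators
$$S_u=\begin{pmatrix}(1-u)S&uSf\\ uf^*S&-(1-u)S'\end{pmatrix},\qquad0\le u\le1.$$
For $u=0$ the η invariant is $\eta(E)-\eta(E')$. For $u=1$ it vanishes, because $1\oplus(-1)$ commutes with the differential and conjugates $S_1$ to $-S_1$.

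We have
$$S_u\simeq(1\oplus f)^*\,(M_u\otimes S)\,(1\oplus f),\qquad M_u=\begin{pmatrix}1-u&u\\u&u-1\end{pmatrix},$$
and $M_u^2\ge1/2$. Each factor is a homotopy equivalence, with bounds independent of $u$. By Lemma 3.1 there is $\Lambda>1$ such that the operators $T_\pm$ of $S_u$ satisfy $\Lambda^{-1}\le|T_\pm|\le\Lambda$ for all $k,F,u$. Consequently
$$T_\pm^{-1}=\Lambda^{-2}\sum_{j\ge0}T_\pm(1-\Lambda^{-2}T_\pm^2)^j,$$
and the $j$-th term has norm at most $(1-\Lambda^{-4})^j$.

Insert this series into (3.4), and subtract $r$ times the same formula for the trivial line bundle. The operators $T_\pm$ and $\dot S$ are local. So there is $a>0$ such that all terms with $j\le ak$ cancel, by (3.5). Since $\dot S$ has trace norm $O(rk^n)$, the remaining terms contribute $O(rk^n(1-\Lambda^{-4})^{ak})$. Integration over $u$ completes the proof. Q.E.D.

## §4. Proof of Theorem 2.2

We apply Theorem 3.3 twice. After a preparation in a), we compare two triangulations in b). In c) we construct an admissible version of the de Rham complex, and in d) we compare it with the cochain complex.

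**a). Controlled chain maps**

Let $K$, $L$ be PL triangulations of $Y$, and give $Y$ the piecewise flat metric of $K$. Let $k\le k'\le2k$. All bounds below are uniform in $k'$.

Let $P$, $P'$ be chosen among $K_k$, $L_{k'}$ and their dual cell complexes. For ${\rm dist}_k$, their cells have bounded diameter, and a ball of fixed radius meets a bounded number of cells.

Call a family of $\Gamma$-equivariant maps of real chain groups $C_*(\widetilde P)\to C_*(\widetilde P')$ *controlled* if its propagation and matrix entries are bounded independently of $k$. We use the same word for maps into $C_*(\widetilde P')\otimes C_*(\widetilde P')$, both factors being required to stay near the original cell. Since $F$ is unitary, the Schur test shows that controlled maps and their transposes induce uniformly bounded local operators.

**Lemma 4.1** *For large $k$ there is a controlled chain map $C_*(\widetilde P)\to C_*(\widetilde P')$ preserving the augmentation, and any two such families are joined by a controlled homotopy. The same is true for maps into $C_*(\widetilde P')\otimes C_*(\widetilde P')$.*

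*Proof.* The polyhedron $Y$ is a Lipschitz neighbourhood retract in a Euclidean space. Hence there is $b$ such that every small ball contracts within the concentric ball which is $b$ times larger.

Fix $R$ and let $k$ be large. A reduced cycle carried by a ${\rm dist}_k$-ball of radius $R$ then bounds in the subcomplex generated by the cells meeting the ball of radius $bR$. This subcomplex has a bounded number of cells, so only finitely many boundary matrices occur. The filling can therefore be chosen with norm at most a constant times that of the cycle. The same holds in a product of two such balls.

Now construct the chain map, or the homotopy, by the usual acyclic carrier induction on dimension, filling one cycle for each $\Gamma$-orbit of cells. There are $n+1$ steps, so all bounds are independent of $k$. Q.E.D.

In particular, every controlled chain map $C_*(\widetilde P)\to C_*(\widetilde P')$ preserving the augmentation has a controlled homotopy inverse.

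A controlled chain map $\Delta:C_*(\widetilde P)\to C_*(\widetilde P')^{\otimes2}$ preserving the augmentation will be called a *diagonal*. For $a,b\in C^*(P',F)$, compose $\Delta$ with $\sigma\otimes\sigma'\mapsto\langle a(\sigma),b(\sigma')\rangle$. This gives a $\Gamma$-invariant cochain, hence a cochain on $P$. Let $\beta_\Delta(a,b)$ be its value on the fundamental cycle, and define $S_\Delta$ from $\beta_\Delta$ as in (3.3).

Any two diagonals satisfy
$$S_\Delta\simeq S_{\Delta'}.\tag{4.1}$$
Indeed, by Lemma 4.1 there is a uniformly bounded pairing $t$ such that for $a$ of degree $p$,
$$\beta_\Delta(a,b)-\beta_{\Delta'}(a,b)=t(\delta a,b)+(-1)^pt(a,\delta b).$$
If $\langle Ha,b\rangle=c_{p-1}t(a,b)$, then $S_\Delta-S_{\Delta'}=H\delta-\delta^*H$.

**b). Proof of part (i)**

Here $F$ ranges over all unitary flat bundles. The pairing (2.1) on $K_k$ comes from the diagonal $\Delta_K$ obtained by antisymmetrizing the Alexander-Whitney diagonal.

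We first check that $C^*(K_k,F)$ is admissible. Only the homotopy equivalence needs proof. Let ${\rm sd}$ be barycentric subdivision, and let $\pi$ be a simplicial approximation of the identity from the barycentric subdivision to $K_k$. Let $\Delta_{\rm AW}$ be the Alexander-Whitney diagonal of the subdivision, with barycentres ordered by increasing dimension. Set
$$\Delta'=(\pi\otimes\pi)\,\Delta_{\rm AW}\,{\rm sd}.$$

Cap product with the fundamental cycle, formed with $\Delta'$, sends the elementary cochain of a simplex to plus or minus the image under $\pi$ of its dual cell (cf. [Mu, §67]). So, up to constants depending only on the degree, $S_{\Delta'}$ is the composite of two maps:

- the isometry from cochains of $K_k$ to chains of the dual complex;
- a controlled chain map, preserving the augmentation, from the dual complex to $K_k$.

Here chains of $K_k$ are identified with cochains, so that $\partial=\delta^*$. By Lemma 4.1, $S_{\Delta'}$ is a homotopy equivalence. By (4.1), so is $S_{K_k}$. The same argument applies to $L_{k'}$.

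The cover by open stars of $L_{k'}$ has Lebesgue number bounded below for ${\rm dist}_k$. Thus the identity has a simplicial approximation with values in $L_{k'}$, defined after a bounded number of barycentric subdivisions of $K_k$. It gives a controlled chain map $f_\#$ from $K_k$ to $L_{k'}$ which preserves the augmentation and the fundamental cycle.

The transpose $f:C^*(L_{k'},F)\to C^*(K_k,F)$ is a local homotopy equivalence. Applying (4.1) to $(f_\#\otimes f_\#)\Delta_K$ and $\Delta_Lf_\#$ gives $f^*S_{K_k}f\simeq S_{L_{k'}}$. Theorem 3.3 now yields
$$|\rho(K_k,F)-\rho(L_{k'},F)|\le C\,r\,e^{-ck},\qquad k\le k'\le2k.\tag{4.2}$$
Small values of $k$ are covered by increasing $C$, since $|\eta(K_k,F)|\le\dim C^m(K_k,F)$.

Taking $L=K$ and summing (4.2) over successive doublings of $k$ proves convergence and (2.4). Taking $k'=k$ shows that the limit depends neither on the triangulation nor on the order of its vertices. This proves (i).

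**c). A bounded de Rham complex**

Now let $Y$ be smooth, with metric $g^{TY}$, and let $K$ be a smooth triangulation. The Riemannian and piecewise flat distances are bi-Lipschitz equivalent. We fix $F$ and consider only the two bundles $F$ and $\mathbf C$.

Let $E$ be the space of $L^2$ forms with values in $F$, and let $D=d+d^*$, both taken for the metric $k^2g^{TY}$. Set
$$\chi(\lambda)=\int_0^\lambda\frac{\sin^2t}{t^2}\,dt,\qquad q(\lambda)=\frac{\chi(\lambda)}\lambda.$$
The function $q$ is even, is comparable to $(1+|\lambda|)^{-1}$, and satisfies $q(0)=1$. Its Fourier transform is supported in $[-2,2]$. Choose an even real Schwartz function $\varphi$ with $\varphi(0)=1$ and compactly supported Fourier transform. We write $q,\varphi$ also for $q(D),\varphi(D)$. These operators preserve degrees and commute with $d$.

Define $J$ on $p$-forms by $\langle Ja,b\rangle=c_p\int_Y\langle a\wedge b\rangle$. In each degree it is a multiple of the Hodge star. It commutes with $D^2$, and satisfies $J^*=J$, $J^2=4$ and $Jd+d^*J=0$. We equip $E$ with
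$$d'=qd,\qquad S=\varphi J.$$

This family is admissible. The differential $d'$ is the degree one part of $\chi(D)$, so it is uniformly bounded with closed range. Both $d'$ and $S$ are local, by finite propagation speed for $e^{itD}$. The bound on the trace norm follows from Weyl's law. Finally $\varphi\simeq1$, through the homotopy $d'^*\big((1-\varphi)/\chi^2\big)(D)$. So $J/4$ is a homotopy inverse of $S$.

**Lemma 4.2** *As $k\to\infty$, $\rho_k(E,F)$ tends to $\rho(Y,F)$.*

*Proof.* Let $a$ be a coexact $(m-1)$-form with $\kappa_m{*da}=\lambda a$. Then
$$i\langle Sd'a,a\rangle=2\varphi(\lambda)\chi(\lambda)\|a\|^2,\qquad\|d'a\|^2=\chi(\lambda)^2\|a\|^2.$$
An orthogonal basis of such eigenforms thus diagonalizes $A$ in degree $m$, with eigenvalues $2\varphi(\lambda)/\chi(\lambda)$.

The nonzero spectrum of the Signature operator consists of these $\lambda$ together with a part symmetric about zero, on which the operator exchanges two different degrees (cf. [APS1, Proposition 4.20]). Hence, with $B_F$ taken for $g^{TY}$,
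$$\eta(E_{k,F})={\rm Tr}[\vartheta(B_F/k)],\qquad\vartheta(\lambda)=\frac2\pi\arctan\frac{2\varphi(\lambda)}{\chi(\lambda)},\quad\vartheta(0)=0.$$

Write ${\rm Tr}'[u(B)]={\rm Tr}[u(B_F)]-r\,{\rm Tr}[u(B_{\mathbf C})]$. For every Schwartz function $u$,
$${\rm Tr}'[u(tB)]=O(t^\infty)\qquad(t\to0^+).\tag{4.3}$$
To see this, cut off the Fourier transform of $u$ smoothly at a small multiple of $1/t$. The inner part contributes zero, by finite propagation speed and (3.5). The outer part is $O(t^\infty)$ in the Schwartz topology, and is estimated by Weyl's law.

By (4.3) and the Mellin transform,
$$\rho(Y,F)=\frac2{\sqrt\pi}\int_0^\infty{\rm Tr}'\big[Be^{-s^2B^2}\big]ds=\lim_{t\to0^+}{\rm Tr}'\big[{\rm sgn}(B)\,{\rm erfc}(t|B|)\big].$$

Near zero, $\vartheta(\lambda)={\rm sgn}(\lambda)-\frac2\pi\arctan\frac{\chi(\lambda)}{2\varphi(\lambda)}$. So $\vartheta(\lambda)-{\rm sgn}(\lambda)\,{\rm erfc}|\lambda|$ is a Schwartz function. A second application of (4.3) proves the lemma. Q.E.D.

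**d). Proof of part (ii)**

Let $w$ be the Whitney map of $K_k$. In barycentric coordinates, it sends the elementary cochain of $(v_0\dots v_p)$ to
$$p!\sum_j(-1)^jt_j\,dt_0\cdots\widehat{dt_j}\cdots dt_p.$$
It takes values in the domain of $d$, and $dw=w\delta$.

Over $(v_0\dots v_n)$, the product of the Whitney forms of $(v_0\dots v_p)$ and $(v_p\dots v_n)$ has integral $p!(n-p)!/(n+1)!$. For faces of complementary dimensions with more than one common vertex, the product vanishes. Comparing with (2.1), we get
$$w^*Jw=S_{K_k}.\tag{4.4}$$

Let $\mathcal R$ denote integration of forms over simplices. By Dupont [Du, Chapter 2], on smooth forms
$$w\mathcal R-1=ds+sd.\tag{4.5}$$
The operator $s$ is given on each ordered simplex by a fixed formula in barycentric coordinates. It is bounded for the supremum norm and commutes with restriction to faces. In particular it applies to $F$-valued forms, and takes values in the domain of $d$.

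For $k^2g^{TY}$, the $n$-simplices $\sigma$ of $K_k$ are uniformly bi-Lipschitz to the standard simplex. Thus $w$ is uniformly bounded. Elliptic estimates on balls of fixed radius also give
$$\|\mathcal R\omega\|^2+\|s\omega\|^2\le C\sum_\sigma\sup_\sigma|\omega|^2\le C'\|(1+D^2)^n\omega\|^2,\tag{4.6}$$
with constants independent of $k$.

In degree $p$, define
$$f=q^pw,\qquad g=\mathcal R\,\varphi q^{-p},\qquad H=q^{p-1}s\,\varphi q^{-p}.$$
The functions $\varphi q^{-p}$ decrease rapidly, so by (4.6) these operators are uniformly bounded. The maps $f$ and $g$ are chain maps between $(C^*(K_k,F),\delta)$ and $(E,d')$, and $f$ is local. From (4.5) we get $fg-\varphi=d'H+Hd'$. Hence $fg\simeq1$.

Next, $f^*Sf=w^*J\psi(D)w$ with $\psi=q^n\varphi$. The operator $G=d^*\big((1-\psi)/\lambda^2\big)(D)$ is uniformly bounded, and $1-\psi(D)=dG+Gd$ on the domain of $d$. By (4.4) and Stokes' formula,
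$$S_{K_k}-f^*Sf=(w^*JGw)\,\delta-\delta^*(w^*JGw).$$

Thus $f^*Sf\simeq S_{K_k}$. Since $S_{K_k}$ is a homotopy equivalence by b), $f$ has a left homotopy inverse as well as the right one $g$. Theorem 3.3 applies and gives $\rho(K_k,F)-\rho_k(E,F)\to0$. With Lemma 4.2, this proves (ii). Q.E.D.

## §5. A real valued formula through Chern-Simons currents

In a) we extend Zhang's formula to manifolds which need not be spin. In b) we determine its integer ambiguity for Signature operators.

**a). Removing the spin condition**

Let $Y$ be closed, oriented, Riemannian and odd dimensional. Let $\mathcal E$ be a Hermitian Clifford module with Clifford connection, locally of the form $S(TY)\otimes\mu$, and let $D^{\mathcal E}$ be its Dirac operator. The local bundles $S(TY)$ and $\mu$ have the same sign ambiguity in their transition functions. The form ${\rm ch}(\mu,\nabla^\mu)$ is globally defined.

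Embed $Y$ in an odd dimensional sphere $X$, with a metric making the embedding isometric and totally geodesic. Let $N$ be the normal bundle. Since $TY\oplus N$ is spin, $S^*(N)\otimes\mu$ is a globally defined $\mathbf Z_2$-graded bundle. This is all that the construction of a geometric direct image in [Z, Section 2a)] requires.

That construction gives a graded Hermitian bundle $\xi=\xi_+\oplus\xi_-$ on $X$, a Hermitian connection $\nabla^\xi$, and an odd self-adjoint endomorphism $V$ which is invertible off $Y$. Near $Y$, and up to a summand on which $V$ is parallel and invertible, $\xi$ is the pull back of $S^*(N)\otimes\mu$. On this pull back $V$ is self-adjoint Clifford multiplication by the normal vector.

Let $\Phi$ multiply $j$-forms by $(2\pi i)^{-j/2}$. By [BZ, Definition 1.3 and Theorem 1.4], the current
$$\gamma^{\xi,V}=\frac1{\sqrt{2\pi i}}\int_0^\infty\Phi\,{\rm Tr}_s\Big[V\exp\big(-(\nabla^\xi+\sqrt TV)^2\big)\Big]\frac{dT}{2\sqrt T}$$
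exists and satisfies
$$d\gamma^{\xi,V}={\rm ch}(\xi_+)-{\rm ch}(\xi_-)-\widehat A^{-1}(N)\,{\rm ch}(\mu)\,\delta_Y,\tag{5.1}$$
where the characteristic forms are those of the given connections. Both assertions are local on $X$, so they need no spin structure on $Y$.

Since $\widetilde K(X)=0$, the bundle $\xi$ has an odd self-adjoint automorphism $W$ after the same trivial bundle is added to $\xi_+$ and $\xi_-$. Put
$${\rm CS}(W)=\int_X\widehat A(TX,\nabla^{TX})\left(\gamma^{\xi,W}-\gamma^{\xi,V}\right).$$

The group $K^1(X)$ acts simply transitively on the stable homotopy classes of $W$. Up to exact forms, it changes $\gamma^{\xi,W}$ by the odd Chern character. By Bott's theorem we may therefore identify $K^1(X)$ with $\mathbf Z$ so that
$${\rm CS}(\nu\cdot W)={\rm CS}(W)+\nu.\tag{5.2}$$

**Theorem 5.1** *There are an embedding and a geometric direct image as above such that, for every $W$,*
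$$\bar\eta(D^{\mathcal E})\equiv{\rm CS}(W)\quad{\rm mod}\ \mathbf Z.\tag{5.3}$$

For spin $Y$ this is [Z, Theorem 2.3], and any embedding and direct image may be used. The proof below adapts [Z, Section 3].

*Proof.* The pair $(TY,\mu)$ has stable structure group $G=({\rm Spin}\times U({\rm rk}\,\mu))/\{\pm1\}$. The rational homology of $BG$ is concentrated in even degrees, so its odd bordism groups are torsion. Hence $\ell$ copies of $(Y,\mu)$ bound a pair $(\widehat Y,\widehat\mu)$, for some $\ell\ge1$. Then $\widehat{\mathcal E}=S(T\widehat Y)\otimes\widehat\mu$ is a graded Clifford module on the $\mathbf Z/\ell$ manifold $\widehat Y$.

Embed $\widehat Y$, as a $\mathbf Z/\ell$ manifold, in a high even dimensional sphere with $\ell$ balls removed. Call the latter $\widehat X$. Choose a metric making the embedding totally geodesic, and a geometric direct image $\widehat\xi$. We take all data to be of product form near the boundary and equal on its $\ell$ components. They restrict there to $Y\subset X$ and $\xi$.

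The theorem of Freed and Melrose [FM] states that the Atiyah-Patodi-Singer index of an elliptic operator on a $\mathbf Z/\ell$ manifold equals, mod $\ell$, the topological index of its symbol. The topological index is invariant under direct images by $\mathbf Z/\ell$ embeddings.

The direct image of the symbol of $D^{\widehat{\mathcal E}}$ is the symbol of the Dirac operator of $\widehat X$ twisted by $\widehat\xi_+-\widehat\xi_-$. As in the spin case, this follows from the identification $S(N)\widehat\otimes S^*(N)=\Lambda(N\otimes\mathbf C)$, which is equivariant under $SO(N)$. So the two indices agree mod $\ell$.

Express both indices by the Atiyah-Patodi-Singer theorem. By (5.1) on $\widehat X$ and Stokes' formula, their interior terms differ by $\ell\int_X\widehat A(TX)\gamma^{\xi,V}$. Dividing by $\ell$, we obtain
$$\bar\eta(D^{\xi_+})-\bar\eta(D^{\xi_-})\equiv\bar\eta(D^{\mathcal E})+\int_X\widehat A(TX)\gamma^{\xi,V}\quad{\rm mod}\ \mathbf Z.$$
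Since $W$ is invertible, the left hand side is congruent to $\int_X\widehat A(TX)\gamma^{\xi,W}$ by [BC, Theorem 2.28] (cf. [Z, (2.14)]). Q.E.D.

**b). Identification of the automorphisms**

The operator $B_F$ is the case $\mu=S(TY)\otimes F$. (With the opposite sign convention for odd dimensional spinors, one reverses the orientation of $Y$ when forming the direct image.) Its kernel has dimension $h(F)=\dim H^{\rm even}(Y,F)$.

Choose direct images for $B_F$ and $B_{\mathbf C}$ satisfying (5.3), and denote their automorphisms by $W_F$ and $W$. Fix a smooth triangulation $K$. With $C,c$ as in (2.4), fix any integer $k\geq1$ with $k>c^{-1}\log(Cr)$.

**Theorem 5.2** *Let $Y$ be any closed oriented Riemannian manifold of odd dimension, and let $F$ be a unitary flat bundle of rank $r$.*

*(i) For arbitrary $W_F$ and $W$, let $\nu\in K^1(X)=\mathbf Z$ be the integer nearest to*
$$\tfrac12\big(\rho(K_k,F)+h(F)-r\,h(\mathbf C)\big)-{\rm CS}(W_F)+r\,{\rm CS}(W).\tag{5.4}$$
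*Then, in $\mathbf R$,*
$$\bar\eta(B_F)-r\,\bar\eta(B_{\mathbf C})={\rm CS}(\nu\cdot W_F)-r\,{\rm CS}(W).\tag{5.5}$$

*(ii) Choose a compact oriented manifold $M$ bounded by $\ell\geq1$ copies of $Y$, with a metric extending $g^{TY}$ as a product near the boundary. Exactly one stable class $W_F$ satisfies*
$$\Big|\,2\,{\rm CS}(W_F)-\rho(K_k,F)-h(F)-\frac r\ell\Big(\int_ML(TM,\nabla^{TM})-{\rm Sign}(M)\Big)\Big|<1,$$
*where $L$ is the Hirzebruch form. For this class, $\bar\eta(B_F)={\rm CS}(W_F)$ in $\mathbf R$.*

*Proof.* The left hand side of (5.5) equals $\frac12(\rho(Y,F)+h(F)-r\,h(\mathbf C))$. By Theorem 5.1, it exceeds ${\rm CS}(W_F)-r\,{\rm CS}(W)$ by an integer. By Theorem 2.2, this integer differs from (5.4) by less than $1/2$. So it is $\nu$, and (5.2) gives (i).

For (ii), [APS1, Theorem 4.14] gives
$$\ell\,\eta(B_{\mathbf C})=\int_ML(TM,\nabla^{TM})-{\rm Sign}(M).$$
When $n\equiv1$ mod $4$, all three terms vanish. By Theorem 2.2, the number subtracted from $2\,{\rm CS}(W_F)$ in (ii) is therefore at distance less than $1$ from $2\bar\eta(B_F)$. By (5.2) and (5.3), $2\,{\rm CS}(W_F)$ takes each value in $2\bar\eta(B_F)+2\mathbf Z$ exactly once. Q.E.D.

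**Remark 5.3** The number ${\rm CS}(W_F)-r\,{\rm CS}(W)$ varies continuously with the metrics and stays in a fixed coset of $\mathbf Z$. It is thus independent of them, and so is (5.4). Part (i) therefore identifies the difference element asked for in [Z, Remark 4.4], without the spectrum of any differential operator. It also gives the formula without the spin condition asked for in [Z, Remark 4.3]. We have not computed numerical values for $C$ and $c$.

**Remark 5.4** For general Dirac operators, no metric independent choice of $W$ makes (5.3) an equality. Along the Berger metrics on $S^3$, eigenvalues of the untwisted Dirac operator cross zero and $\bar\eta(D)$ jumps [H]. On the other hand, ${\rm CS}(W)$ is continuous when $W$ is carried along the deformation.
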